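\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\mP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Zieve's conjecture on the Hurwitz problem in positive genus and large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hurwitz problem asks which ramification data are realized by coverings of the sphere. We show that in all sufficiently large degrees, ramification data of positive genus are realizable whenever the entries of each partition have no common factor. Thus Zieve's conjecture holds, outside finitely many degrees, for the torus and for every surface of higher genus. We also show that in large degree $d$, the Riemann--Hurwitz condition alone suffices in positive genus if and only if $d$ is prime to $6$.
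\end{abstract}
\maketitle

\section{Introduction}

A degree $d$ covering of $\mP^1$ by a compact connected Riemann surface attaches a partition of $d$ to each branch point, namely the ramification indices above it. The Hurwitz existence problem asks which tuples of partitions arise in this way. For a partition $A$ of $d$ with $\ell(A)$ entries, put $v(A)=d-\ell(A)$. As in \cite{KLN}, a tuple $E=(E_1,\dots,E_r)$ of partitions of $d$ is a \emph{ramification data} if its \emph{genus}
\[
g=1-d+\tfrac12\sum_{i=1}^r v(E_i)
\]
is a nonnegative integer, and is \emph{realizable} if it comes from a covering. The symbol $a^*$ means that all remaining entries equal $a$.

Data containing the partition $[d]$ are realizable \cite{EKS}, and the exceptions containing a partition with two entries are classified \cite{Pak,BP}. The nonrealizable triples have been listed by computer up to degree $31$ \cite{Zheng,BP,Wang}. The subtle cases are those of genus $0$ and $1$. In genus $1$, K\"onig, Leitner and Neftin \cite{KLN} studied almost-regular data, and realized those of small error in large degree, apart from four families:
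\begin{gather*}
(A)\ [1,3,2^*][2^*][2^*][2^*],\qquad (B)\ [2,4,3^*][3^*][3^*],\\
(C)\ [2^*][3,5,4^*][4^*],\qquad (D)\ [2^*][3^*][5,7,6^*].
\end{gather*}
These are nonrealizable, see \cite{IKRSS,CZ} and \cite[Section 5]{KLN}.

Call a partition \emph{primitive} if its entries have greatest common divisor $1$. Each of (A)--(D) contains an imprimitive partition. Zieve conjectured that $E$ is realizable whenever all the $E_i$ are primitive and $\sum_i(1-1/\lcm E_i)\ne2$, see \cite[Section 3.9]{Pet}. Liu, Sun, Xu, Ye and Zhou \cite{Liu} reduced the conjecture to $r=3$. Song, Wen and Zhang \cite{SWZ} recently proved that all ramification data of prime degree are realizable.

In positive genus Zieve's second condition is automatic, since a nontrivial primitive partition has $v(E_i)<d(1-1/\lcm E_i)$. We prove the conjecture there in all but finitely many degrees.

\begin{theorem}\label{thm:main}
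There is a constant $d_0$ such that every ramification data of genus $g\ge1$ and degree $d\ge d_0$ whose partitions are all primitive is realizable.
\end{theorem}

Neither $g$, nor $r$, nor the size of the entries is bounded here. Most of the work concerns the torus. The same method determines the large degrees in which no hypothesis is needed.

\begin{theorem}\label{thm:six}
Let $d\ge d_0$. Then all ramification data of degree $d$ and positive genus are realizable if and only if $d$ is prime to $6$.
\end{theorem}

The ``only if'' part is given by (A) and (B). We do not compute $d_0$, and we do not settle the conjecture in genus $0$.

Our main tool is a gluing theorem, Theorem \ref{thm:glue}. Suppose that some of the entries of $E$ are realized by a covering of degree $m$, in which a few marked points may have arbitrary ramification, and that $p=d-m$ is a prime larger than $d/2$. Then $E$ is realizable, provided that the genus is large enough to pay for the marked points. No information on the remaining entries is needed. They are supplied by a $p$-adic covering whose reduction is the Frobenius map. When $m=0$ this is the construction of \cite{SWZ}, which rests on work of Henrio \cite{Hen} and Wewers \cite{Wew}. Our gluing uses the normal form for coverings of annuli due to Brezner and Temkin \cite{BT}.

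It then remains to find enough marked coverings to make $d-m$ prime. The most frequent small entries of $E$ single out a spherical or Euclidean orbifold, and we build the coverings from its geometry.

Section \ref{sec:prelim} collects known results and defines the marked coverings. Section \ref{sec:glue} proves the gluing theorem, and Section \ref{sec:proofs} proves Theorems \ref{thm:main} and \ref{thm:six}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Dessins and known results}
A ramification data is realizable if and only if there are permutations of the given cycle types with product $1$ that generate a transitive group. The positions of the branch points play no role. For a triple, it is equivalent to give a dessin whose black vertices, white vertices and faces have the prescribed degrees \cite{LZ}.

Call $M$ a \emph{product} of $A$ and $B$ if some permutations of types $A$ and $B$ have a product of type $M$. If replacing two partitions of $E$ by a product gives a realizable data, then $E$ is realizable. We use the following results.

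\begin{enumerate}
\item[(F1)] Every ramification data of prime degree is realizable \cite{SWZ}.
\item[(F2)] Let $A,B$ be partitions of $S$ with $n$ entries in total, and let $\kappa$ be the greatest common divisor of these entries. If $n-1\le S/\kappa$, then the genus $0$ triple $(A,B,[n-1,1^*])$ is realizable \cite{Boc,Zan}.
\item[(F3)] If $v(A)+v(B)\le d-1$, then $A,B$ have a product $M$ with $v(M)=v(A)+v(B)$ \cite[Lemma 4.2]{EKS}.
\item[(F4)] If $v(E_1)+v(E_2)\ge d-1$ and $\sum_{i\ge3}v(E_i)\ge d-1$, then $E_1,E_2$ have a product $M$ with $\ell(M)\le2$ such that $(M,E_3,\dots,E_r)$ is a ramification data. For odd $d$, $M$ is $[d]$ or $[d-1,1]$ \cite[Proposition 2.6]{BP}.
\item[(F5)] A ramification data containing a partition $M$ with $\ell(M)\le2$ is realizable if its other partitions are primitive. It is also realizable if $d$ is odd and $M$ is $[d]$ or $[d-1,1]$. See \cite[Propositions 5.2, 5.3]{EKS}, \cite[Theorem 3.1]{BP} and \cite[Section 2]{Liu}.
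\item[(F6)] Consider a covering of $\mP^1$ over $\CC_p$ whose monodromy group has order prime to $p$ and whose branch points have distinct reductions. It has good reduction, with the same ramification. Over a residue disc with coordinate $z$, centered at the branch point if there is one, it is a disjoint union of Kummer coverings $z^{1/e}$, where $e$ runs over the indices above the center \cite[Exp.~XIII]{SGA}.
\end{enumerate}

\subsection{Pieces}
Let $E=(E_1,E_2,E_3)$ be a ramification data, attached to the points $P_1=0$, $P_2=1$, $P_3=\infty$. Its genus satisfies
\begin{equation}\label{eq:RH}
\ell(E_1)+\ell(E_2)+\ell(E_3)=d+2-2g.
\end{equation}

\begin{definition}
A \emph{piece} of $E$ is a covering $Y\to\mP^1$, with $Y$ possibly disconnected, together with finitely many marked points of $Y$, such that:
\begin{enumerate}
\item every component of $Y$ has a marked point;
\item every ramified point not above a $P_i$ is marked, and the marked points not above a $P_i$ have distinct images;
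\item the indices of the unmarked points above $P_i$ form a submultiset $U_i$ of $E_i$.
\end{enumerate}
Its \emph{cost} is the sum of the genera of the components, plus the number of marked points, minus the number of components.
\end{definition}

If we specify no mark on a component, a general point of it is understood to be marked. So a connected piece of genus $0$ costs $0$ with at most one mark, and costs $1$ with two marks. A disjoint union of pieces that use disjoint entries of $E$ is a piece, and the costs add.

For a piece of degree $m$, let $R_i$ be the list consisting of the entries of $E_i\setminus U_i$ and the negatives of the marked indices above $P_i$. Its sum is $d-m$.

\begin{lemma}\label{lem:count}
Suppose the piece has cost $c$. Let $n_i$ be the length of $R_i$, and let $e_1,e_2,\dots$ be the indices of the marked points not above a $P_i$. Then
\[
\sum_{i=1}^3(n_i-1)+\sum_j(e_j+1)+2(g-c)=d-m-1.
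\]
\end{lemma}

\begin{proof}
Let $f_i$ be the number of marks above $P_i$, so that $n_i=\ell(E_i)-|U_i|+f_i$. The Riemann--Hurwitz formula gives $\chi(Y)=\sum_i(|U_i|+f_i)-m-\sum_j(e_j-1)$. Combine this with \eqref{eq:RH} and with $2c=2\sum_i f_i+2\sum_j1-\chi(Y)$.
\end{proof}

\section{A method for gluing coverings}\label{sec:glue}

In this section $p$ is an odd prime, $K=\CC_p$, and $k$ is the residue field of $K$. Since $K\cong\CC$ as fields, we may realize ramification data over $K$. A list of integers $r_1,\dots,r_n$ \emph{admits a tail} if none is divisible by $p$, and there are distinct $a_j\in k$ and $c\in k^\times$ with
\begin{equation}\label{eq:tail}
\sum_j\frac{r_j}{y-a_j}=\frac{c}{\prod_j(y-a_j)}.
\end{equation}

\begin{theorem}\label{thm:glue}
Let $E$ be a triple of degree $d$ and genus $g$, with a piece of degree $m$ and cost at most $g$. Suppose $p=d-m$ is an odd prime. Then $E$ is realizable in each of the following cases:
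\begin{enumerate}
\item[(a)] the monodromy group of the piece has order prime to $p$, and $R_1,R_2,R_3$ admit tails;
\item[(b)] $p>d/2$, and $p$ is not an entry of $E$.
\end{enumerate}
\end{theorem}

\subsection{Three lemmas}
The first lemma is a case of \cite[Proposition 3.16]{Hen}.

\begin{lemma}\label{lem:tail}
Let $n\ge2$. If $r_1+\dots+r_n$ is divisible by $p$ and no nonempty proper subsum is, then $r_1,\dots,r_n$ admits a tail.
\end{lemma}

\begin{proof}
The $n-2$ homogeneous equations $\sum_j r_ja_j^i=0$, $1\le i\le n-2$, have a nonzero solution with $a_n=0$. For it, the left side of \eqref{eq:tail} is $O(y^{-n})$ at infinity. This function is nonzero, because the $a_j$ are not all equal and no proper subsum vanishes. Hence it has $n$ distinct poles, and \eqref{eq:tail} follows.
\end{proof}

\begin{lemma}\label{lem:center}
Let $n_1,n_2,n_3,k_1,\dots,k_s\ge2$ be integers with $\sum(n_i-1)+\sum k_j=p-1$. There are distinct $t_j\in k\setminus\{0,1\}$, a constant $c\ne0$, and $\bar H\in k(x)$ with poles only at the $t_j$ and $\infty$, such that
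\[
x^{p-1}+\bar H'=c\,x^{p-n_1}(x-1)^{p-n_2}\prod_j(x-t_j)^{-k_j}.
\]
\end{lemma}

\begin{proof}
Put $D=x^{n_1-1}(x-1)^{n_2-1}\prod_j(x-t_j)^{k_j-1}$, which has degree $p-n_3-s$. Put $L=-\sum_{i=1}^{p-1}x^{-i}/i$, so that $L'=1/(x(x-1))+O(x^{-p-1})$. Require the coefficients of $x^{-1},\dots,x^{-s}$ in $DL$ to vanish. These are $s$ equations on $(\mP^1)^s$ of positive degree in each $t_j$, so they have a solution. If $t_j=\infty$, the corresponding factor is omitted from $D$.

Let $\delta=\deg D$, and let $Q$ be the polynomial part of $DL$. Then
\[
\eta:=\frac1{x(x-1)}-\Big(\frac QD\Big)'=O(x^{-\delta-s-2}),
\]
and $\eta\neq0$ because it has a nonzero residue at $0$. Let $s'$ be the number of distinct values among the $t_j$ outside $\{0,1,\infty\}$. The denominator of $\eta$ has degree at most $\delta+2+s'$. Hence $s'=s$, and $\eta=c\,x^{-n_1}(x-1)^{-n_2}\prod(x-t_j)^{-k_j}$.

Now multiply by $x^p(x-1)^p$, and use that $x^{p-1}(x-1)^{p-1}-x^{p-1}=x^p+\dots+x^{2p-2}$ is the derivative of a polynomial.
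\end{proof}

Write $\|\cdot\|$ for the supremum norm on an annulus. A \emph{coordinate change} is a substitution $s\mapsto cs(1+u(s))$ with $|c|=1$ and $\|u\|<1$. The following normal form is from \cite{BT}; we include a proof.

\begin{lemma}\label{lem:annulus}
Let $\nu<p$ be an integer prime to $p$, and let $f=\sum a_is^i$ converge on a closed annulus inside $|p|^{1/(p-\nu)}<|s|<1$. Assume that $|a_p|=1$ and $|a_\nu|=|p|$, and that at every radius $a_ps^p$ strictly dominates the other terms of $f$ and $\nu a_\nu s^{\nu-1}$ strictly dominates the other terms of $f'$. Then coordinate changes in the source and target turn $f$ into $s^p+ps^\nu$.
\end{lemma}

\begin{proof}
After scaling, $a_p=1$ and $a_\nu=p$. Separating the exponents divisible by $p$, write $f=F(s^p)+ps^\nu(1+u)$, where $F(z)=z(1+v(z))$ and $\|u\|,\|v\|<1$. For $|h|<|z|$ we have $|F(z+h)-F(z)-h|\le\|v\||h|$, and the same holds for $F^{-1}$. Composing with $F^{-1}$, we may therefore assume
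\[
f=s^p+ps^\nu(1+u),\qquad \delta:=\|u\|<1 .
\]
Put $\sigma=s(1+u)^{1/\nu}$, and write $s=\sigma(1+\sum w_i\sigma^i)$, where the sum has norm at most $\delta$. Then
\[
f=F_1(\sigma^p)+p\sigma^\nu(1+\sigma^{p-\nu}u_1),\qquad F_1(z)=z\Big(1+\sum w_i^pz^i\Big),\qquad\|u_1\|\le\delta.
\]
Composing with $F_1^{-1}$ restores the previous form, with $\delta$ replaced by at most $\max(\|s^{p-\nu}\|\delta,\delta^p)$. So the process can be repeated, and the coordinate changes converge.
\end{proof}

\subsection{Proof of Theorem \ref{thm:glue}(a)}
Each $n_i$ is at least $2$, since $R_i$ has sum $p$ and no element divisible by $p$. Let $k_1,\dots,k_s$ be the numbers $e_j+1$ of Lemma \ref{lem:count}, followed by $2(g-c)$ if $g>c$. They satisfy the hypothesis of Lemma \ref{lem:center}, which provides points $t_j$ and a function $\bar H$.

Call $P_1,P_2,P_3,t_1,\dots,t_s$ the \emph{ends}. Give the end $P_i$ the number $\nu=p+1-n_i$, and the end $t_j$ the number $\nu=1-k_j$. In all cases $\nu<p$ and $p\nmid\nu$.

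\smallskip\noindent\emph{The center.}
Lift the $t_j$ to $\tilde t_j\in K$. Lift $\bar H$ coefficientwise to a function $H$ with poles at the $\tilde t_j$ and $\infty$, and put $\varphi=x^p+pH$. At the ends $0,1,t_j,\infty$ use the source coordinates $s=x,\ x-1,\ x-\tilde t_j,\ 1/x$, and the target coordinates $z=\varphi,\ \varphi-1,\ \varphi-\tilde t_j^{\,p},\ 1/\varphi$.

The reduction of $\varphi$ is $x^p$. By Lemma \ref{lem:center}, the reduction of $\varphi'/p$ has no zeros or poles away from the ends, and at each end the reduction of $p^{-1}dz/ds$ has order $\nu-1$. Hence the following holds for $\rho<1$ close to $1$. Let $X$ be the set where $|s|\ge\rho$ for all ends, and $U$ the set where $|z|\ge\rho^p$ for all ends. Then $\varphi\colon X\to U$ is finite \'etale of degree $p$. Moreover, at each end $z(s)$ satisfies the hypotheses of Lemma \ref{lem:annulus} on a thin annulus $\rho\le|s|\le\rho'$.

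Realize the piece $Y$ over $K$, placing the image of the mark of index $e_j$ at $\tilde t_j^{\,p}$. Over $U$ we take the \'etale covering $X\sqcup Y|_U$, of degree $d$. By (F6), near each end $Y$ is a union of Kummer coverings, one for each point above the center.

\smallskip\noindent\emph{The tails.}
For each end we define a map $\bar\psi$ from a curve over $k$ to $\mP^1$. It has a pole $O$ of order $p$, at which $d\bar\psi$ has order $-\nu-1$.
\begin{itemize}
\item For $P_i$, take $\bar\psi=\prod(y-a_j)^{r_j}$, with $R_i$ and the $a_j$ as in \eqref{eq:tail}.
\item For a mark of index $e=k_j-1$, take $\bar\psi=y^p+y^{-e}$.
\item For $k_j=2(g-c)$, apply Lemma \ref{lem:tail} to the partition $[1^{k_j+1},2^*]$ of $p$. This gives a polynomial $F_1F_2^2$ of degree $p$ whose derivative is a nonzero multiple of $F_2$, with $F_1$ squarefree of degree $k_j+1$. Take $\bar\psi=vF_2(x)$ on the curve $v^2=F_1(x)$. Then $d\bar\psi$ is a nonzero multiple of $dx/v$.
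\end{itemize}
The other poles of $\bar\psi$ have as orders the marked indices belonging to this end. Over the affine line $\bar\psi$ is unramified, except in the first case over $0$, where its indices are $E_i\setminus U_i$.

Lift the coefficients in these formulas to $K$, and call the resulting function $w=\psi$. It has the same degree and pole orders as $\bar\psi$. For $R>1$ close to $1$, its ramification over $|w|\le R$ is that of $\bar\psi$ over the affine line. The preimage of $1<|w|\le R$ consists of one annulus for each pole. The annulus of a tame pole of order $e$ is the Kummer covering $w^{1/e}$.

On the annulus of $O$, let $1/y$ be an integral local parameter. For $|y|>1$ close to $1$, a unit multiple of $y^p$ dominates $\psi$, and a unit multiple of $y^{\nu-1}$ dominates $d\psi/dy$. Choose $\pi$ with $\pi^{p-\nu}=p$, and put $s=\pi y$ and $z=\pi^pw$. Then $z(s)$ satisfies the hypotheses of Lemma \ref{lem:annulus} on a thin annulus with $|s|$ slightly larger than $|\pi|$.

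\smallskip\noindent\emph{The gluing.}
For each end, the map $z=s^p+ps^\nu$ is finite \'etale of degree $p$ on $|\pi|<|s|<1$. By Lemma \ref{lem:annulus}, it is isomorphic to $\varphi$ on a thin outer annulus and to $\psi$ on a thin inner annulus. Use these isomorphisms to glue the sources together and the targets together. In the target, this joins $U$ to a disc by an annulus.

A Kummer covering of degree prime to $p$ is unchanged, up to isomorphism, by a coordinate change in the target. So each Kummer covering coming from $Y$ extends across the joining annulus. If it belongs to a marked point, glue it to the annulus of the corresponding pole of $\psi$. Otherwise extend it over the disc as $w^{1/e}$. For an end $t_j$, the unmarked points have $e=1$.

We obtain a finite morphism $C\to B$ of degree $d$ between smooth proper rigid curves, which are algebraic \cite{FvP}. The reduction of $B$ is a tree of projective lines, so $B\cong\mP^1$. The curve $C$ is connected, because every component of $Y$ has a mark. The morphism ramifies only above the centers of the discs of $P_1,P_2,P_3$, with indices $(E_i\setminus U_i)\cup U_i=E_i$. \qed

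\subsection{Proof of Theorem \ref{thm:glue}(b)}
Since $m<p$, the monodromy group of any piece of degree $m$ has order prime to $p$. No element of $R_i$ is divisible by $p$. By (a) and Lemma \ref{lem:tail}, it suffices to modify the piece until no $R_i$ has a nonempty proper subsum divisible by $p$.

Such a subsum lies in $[-m,p+m]$, so it or its complement equals $0$. Take a minimal sublist with sum $0$. It consists of $u$ entries of $E_i$ and the negatives of $u'$ marked indices, each with total $S$. Let $T,T'\subset\{1,\dots,S\}$ be their sets of partial sums. By minimality $T\cap T'=\{S\}$.

Let $c$ be the cycle $(1\,2\cdots S)$, and let $c_T$ be the increasing cycle on $T$. The cycles of $c\,c_T^{-1}$ are the intervals ending at the points of $T$, and likewise for $T'$. Moreover,
\[
c\,c_{T'}^{-1}=(c\,c_T^{-1})\,\tau,\qquad \tau=c_Tc_{T'}^{-1},
\]
and $\tau$ is a cycle of length $u+u'-1$ that meets every interval of $T'$.

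Identify the $u'$ marked cycles of the monodromy at $P_i$ with $c\,c_{T'}^{-1}$. Replace them by the unmarked cycles of $c\,c_T^{-1}$, and add a new branch point with monodromy $\tau$, marking the point given by $\tau$. This is again a piece of degree $m$. In Lemma \ref{lem:count}, $n_i$ drops by $u+u'$ and a new term $e+1=u+u'$ appears, so the cost is unchanged. The list $R_i$ has become shorter, so the process ends. \qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Reduction arguments}
Both theorems follow from the next proposition on triples.

\begin{proposition}\label{prop:triples}
There is $d_0$ such that a triple of degree $d\ge d_0$ and genus $g\ge1$ is realizable if its partitions are primitive, or if $d$ is prime to $6$, or if $g\ge d/8$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:six}, given the proposition]
We follow \cite{EKS,Liu}, taking care to keep the genus positive. Discard trivial partitions and use induction on $r\ge3$. Let $r\ge4$, and order the partitions so that $v_i=v(E_i)$ is nondecreasing.

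If $v_1+v_2\ge d-1$, then (F4) and (F5) apply. Otherwise (F3) gives a data of the same genus with $r-1$ partitions. This proves Theorem \ref{thm:six}.

For Theorem \ref{thm:main}, (F3) and (F5) also settle the case $v_1+v_2=d-2$. So let $v_1+v_2\le d-3$. Then $E_1$ has at least $d-2v_1>0$ entries $1$. If $E_2$ also has an entry $1$, apply (F3) to the other $d-1$ letters. The product has an entry $1$, so it is primitive, and induction applies.

Otherwise $v_i\ge d/2$ for $i\ge2$. If $r\ge5$, apply (F4) to $E_2,E_3$, and then (F5). Let $r=4$. If all entries of $E_2$ are at least $4$, then $v_2\ge3d/4$ and $g\ge d/8$, so (F3) and the proposition apply.

In the remaining case $E_2$ has an entry $s\in\{2,3\}$, and an entry $y$ prime to $s$. The number of entries $1$ in $E_1$ is at least
\[
d-2v_1\ge 2v_2-d+6=\sum_{e\in E_2}(e-2)+6\ge s+y.
\]
Set aside $s,y$ and $s+y$ of these ones. Then (F3) applies to the remaining $d-s-y$ letters. The resulting product contains $s$ and $y$, so we obtain a primitive triple of genus $g$.
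\end{proof}

Suppose the proposition fails for a sequence of triples $E$ with $d\to\infty$. We pass to subsequences freely, and $o(\cdot)$ refers to this sequence. We show that its terms are eventually realizable.

Primes will be supplied by the prime number theorem in arithmetic progressions. For fixed $N$ and $\eps>0$, the number of primes in a given reduced class modulo $N$, in any subinterval of $[0,d]$ of length $\eps d$, tends to infinity. The prime $p$ will always exceed $d/3$, and we always choose it different from the at most nine entries of $E$ of that size.

Suppose first that $g\ge\eps d$ for a fixed $\eps>0$. The covering $z^m$, of type $[1^m][m][m]$, with all its $m+2$ points marked, is a piece of cost $m+1$. Choose $m<g$ with $d-m$ prime and apply Theorem \ref{thm:glue}(b). So from now on $g=o(d)$. In particular, \emph{the partitions are primitive unless $d$ is prime to $6$}.

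Let $w_i(s)$ be the limit of the multiplicity of $s$ in $E_i$ divided by $d$. Put
\[
\lambda_i=\sum_s w_i(s),\qquad \sigma_i=\sum_s s\,w_i(s)\le1 .
\]
At most $d/M$ entries of $E_i$ exceed $M$, so $\lambda_i=\lim\ell(E_i)/d$. By \eqref{eq:RH}, $\sum\lambda_i=1$.

Let $a_i$ be the least $s$ with $w_i(s)>0$, or $\infty$ if there is none, and order the partitions so that $a_1\le a_2\le a_3$. For finite $a_i$ put $\rho_i=a_iw_i(a_i)$. Since $\lambda_i\le1/a_i$, we have $\sum1/a_i\ge1$. If equality holds, then $\rho_i=1$ for every finite $a_i$. We call $[a_1,a_2,a_3]$ the \emph{type} of the sequence.

Three cases follow at once from Theorem \ref{thm:glue}(b), with a prime $p=d-m$ such that $m=o(d)$.
\begin{itemize}
\item If $a_1=1$, use $[1^m][m][m]$ with both entries $m$ marked.
\item If $a_1=a_2=2$ and $d$ is odd, use the dihedral covering $[2^*][2^*][m/2,m/2]$ with both entries $m/2$ marked.
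\item If $a_1=a_2=2$, $d$ is even and $g\ge2$, use the Chebyshev polynomial $T_m$, of type $[1,2^*][1,2^*][m]$, with $1,1,m$ marked.
\end{itemize}
There remain the type $[2,2,\infty]$, the spherical types, and the Euclidean types.

\subsection{The type $[2,2,\infty]$}
Here $d$ is even, $g=1$, $\rho_1=\rho_2=1$ and $\ell:=\ell(E_3)=o(d)$. Each of $E_1,E_2$ has at least two odd entries. Let $z=2t+1$ be the smallest of all these, say in $E_1$. If $z=1$, use $T_m$ with only two marks. So let $z\ge3$. By \eqref{eq:RH},
\[
\ell=\sum_{e\in E_1\cup E_2}(e/2-1)\ge2z-4.
\]
By (F5) we may assume $\ell\ge3$, and then $t\le\ell/3$. Let $c_1\le\dots\le c_t$ be the $t$ smallest entries of $E_3$, and let $S$ be their sum. Then $S\le d/3$ and $c_t\le d/(2t+1)$. For $t\ge2$ put $\kappa=\gcd(c_1,\dots,c_{t-1})$.

Choose $x\in(d/10,d/6)$ such that $p=d-S-x$ is prime and $x\ne c_t$, and such that $\kappa\nmid x$ if $t\ge2$ and $\kappa\ge3$. The last condition excludes one class of primes modulo $\kappa$. It can be met by the Siegel--Walfisz theorem if $\kappa\le\log^2d$, and by counting otherwise. Then $p>d/2$, and $S+x$ is odd. By Theorem \ref{thm:glue}(b), it suffices to realize the genus $0$ triple
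\begin{equation}\label{eq:pendant}
[z,2^*]\,[1,2^*]\,[c_1,\dots,c_t,x],
\end{equation}
and to mark its entries $1$ and $x$.

Suppose that we can decrease one of $c_1,\dots,c_t,x$, keeping it positive, so that the resulting numbers split into two classes $A,B$ with the same sum $S'$, and so that $t$ is at most $S'$ divided by their greatest common divisor. The amount $\lambda$ of the decrease is necessarily odd. By (F2) there is a function $\psi$ of type $(A,B,[t,1^*])$. The function $(\psi+1/\psi)/2$ has type $[2t,2^*][2^*]$ over $\pm1$ and $A\cup B$ over $\infty$. In its dessin every face meets the vertex of degree $2t$. Attaching a path of $\lambda$ edges to that vertex, inside the decreased face, gives \eqref{eq:pendant}.

We now find such a decrease. If $S<x$, decrease $x$ to $S$. If $S\ge x$ and $t=1$, decrease $c_1$ to $x$. Otherwise $S\ge x$ and $t\ge2$. Changing signs one at a time, we find signs for which
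\[
w=\Big|x+\sum_{i<t}\pm c_i\Big|\le c_t .
\]
By parity $w\ne c_t$.
\begin{itemize}
\item If $\kappa\ge3$, then $w>0$, and we decrease $c_t$ to $w$. The greatest common divisor is at most $\kappa/2$, and $2S'>(t-1)\kappa$, as required.
\item If $\kappa\le2$ and $w>0$, decrease $c_t$ to $w$. If $\kappa\le2$ and $w=0$, decrease $x$ to $|x-c_t|$, which lies in $(0,x)$ because $c_t\le d/5<2x$. In both cases the greatest common divisor is at most $2$, while $2S'\ge d/10$ and $t=o(d)$.
\end{itemize}

\subsection{The spherical types}
These are $[2,2,a]$ with $a$ finite, $[2,3,3]$, $[2,3,4]$ and $[2,3,5]$. Let $G\subset\mathrm{PGL}_2(\CC)$ be the corresponding finite group and $N$ its order, so that $\sum1/a_i=1+2/N$. The Galois covering $\mP^1\to\mP^1/G$ is a piece of cost $0$.

Call a piece of degree $m_0$ \emph{good} if its cost is at most $g$, if $d-m_0$ is prime to $N$, and if it leaves at least $\eps d$ of the entries $a_i$ unused for each $i$, for some fixed $\eps>0$. Adding $o(d)$ copies of the Galois covering to a good piece makes $d-m$ prime. Hence Theorem \ref{thm:glue}(b) applies if $\lim m_0/d<1/2$. In two cases we will only know $\lim m_0/d\le1/2$. There $p>0.4d$, and we will check hypothesis (a) instead.

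If $w_i$ is supported on multiples of $a_i$, then $\lambda_i\le\rho_i/a_i+(\sigma_i-\rho_i)/(2a_i)$, that is,
\begin{equation}\label{eq:budget}
\frac1{a_i}-\lambda_i\ \ge\ \frac{(1-\rho_i)+(1-\sigma_i)}{2a_i}.
\end{equation}
The left sides, for $i=1,2,3$, add up to $2/N$.

\subsubsection{Odd degree}
The type is $[2,3,a]$. For a prime $q\in\{3,5\}$ dividing $N$, let $I_q$ be the covering $\mP^1/C_q\to\mP^1/G$. Its degree $N/q$ is divisible by every prime factor of $N$ except $q$. Its indices are the $a_i$, apart from two indices $1$. With these two marked, it is a piece of cost $1$. The union of the $I_q$ over the primes $q$ dividing both $d$ and $N$ is therefore good, unless the type is $[2,3,5]$, $15\mid d$ and $g=1$.

In that case $E_2$ has at least two entries prime to $3$, and $E_3$ has at least two entries prime to $5$. Among these choose an entry $y$, with corresponding prime $q$, for which $y/q$ is minimal. Let $q'$ be the other prime. Compose $I_q$ with a map $z^y$ branched at the two special points. This has degree $60y/q$, and its indices are the $a_i$ apart from two indices $y$ in the same fiber. Mark one of these two, and add $I_{q'}$ with its two marks. The result has cost $1$, and $d-m_0$ is prime to $60$. If $y=o(d)$ we are done.

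Otherwise let $y/d\to\zeta>0$. Then \eqref{eq:budget} holds for $i=2,3$, and $1-\rho_i\ge1-\sigma_i\ge2a_i\zeta/q$. Also $1/2-\lambda_1\ge(1-\rho_1)/6$. Since the left sides add up to $1/30$, we get $60\zeta/q\le1/2$, and $\rho_i\ge2/3$ for all $i$. So the piece is good, $\lim m_0/d\le1/2$, and all entries of $E$ are smaller than $p$.

The order of the monodromy group involves only primes dividing $60y$, so it is prime to $p$. A proper subsum of $R_i$ divisible by $p$ would give, as before, a nonempty subsum equal to $0$. For the list with two elements $-1$ this is impossible, since the other elements are at least $3$. For the list containing $-y$, the minimality of $y$ shows that it can only come from another entry equal to $y$. In that event we use this entry and remove the mark. Thus Lemma \ref{lem:tail} and Theorem \ref{thm:glue}(a) apply.

\subsubsection{Even degree}
We use pieces of prime degree $q$, provided by (F1). Suppose that $U_i\subset E_i$ have at least $q$ entries in total, that one $U_i$ has sum $q$, and that the other two have smaller sums. Discard entries from the latter two until exactly $q$ remain in total, and complete each of the two to a partition of $q$ by one marked entry. This gives a genus $0$ triple, hence a piece of cost $1$. In the same way, if all three sums are less than $q$, we get a piece of cost $2$.

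Since $d$ is even, there are classes $q$ modulo $N$ for which $q$ and $d-q$ are both prime to $N$. If $g\ge2$, take such a prime $q\approx\eps d$ with $\eps$ small, and let each $U_i$ consist of entries $a_i$. There are enough entries in total because $\sum1/a_i>1$, and we obtain a good piece. So let $g=1$.

\smallskip\noindent\emph{Case 1: some $E_i$ has a submultiset with sum $u=o(d)$, such that $u$ and $d-u$ are prime to $a_i$.}
Argue as above with $q\equiv u\pmod{a_i}$, letting $U_i$ consist of this submultiset and of entries $a_i$, with sum exactly $q$.

\smallskip
Assume from now on that Case 1 does not occur. Among the partitions with $a_i=2$, let $E_1$ have the largest $\lambda_i$. Then $\lambda_1\ge1/3$, so $\sigma_1\ge2/3$. Let $y$ be the smallest odd entry of $E_1$. We have $y/d\to\zeta>0$. Since there is a second odd entry $y'$, we get $\sigma_1\le1-2\zeta$, and so $\zeta\le1/6$.

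\smallskip\noindent\emph{Case 2: $\sigma_2<1$ or $\sigma_3<1$.}
For $\theta\le1/2$ close to $1/2$, put $\theta_1=(\theta-\zeta)/\sigma_1$, and $\theta_i=\min(\theta/\sigma_i,3/4)$ for $i=2,3$. These numbers lie in $(0,3/4]$. At $\theta=1/2$ they are all at least $1/2$, and one of them is larger. So we can fix $\theta<1/2$ with $\sum\theta_i\lambda_i>\theta$.

Take a prime $q\approx\theta d$ with $d-q$ prime to $N$, and a large constant $M$. For each $s\le M$ with $w_i(s)>0$, put into $U_i$ a fraction slightly less than $\theta_i$ of the entries $s$ of $E_i$. Add to $U_1$ the entry $y$, and as many further entries $2$ as are needed to reach the sum $q$. Then $U_2$ and $U_3$ have sums less than $q$, and there are more than $q$ entries in total. We obtain a good piece with $\lim m_0/d<1/2$.

\smallskip\noindent\emph{Case 3: $\sigma_2=\sigma_3=1$.}
All entries of $E_2$ and $E_3$ are now $o(d)$. An odd entry would give Case 1 if $a_2$ or $a_3$ were $2$ or $4$, so the type is $[2,3,3]$ or $[2,3,5]$. If $E_i$, for $i=2$ or $3$, had two entries $u,u'$ prime to $a_i$, then one of $u$, $u'$, $u+u'$ would give Case 1. So it has exactly one such entry, and $d$ is prime to $a_2a_3$.

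Let $V\subset G$ be a Klein four-group. The covering $\mP^1/V\to\mP^1/G$ has degree $N/4$ and type $[1,1,1,2^*][3^*][a_3^*]$. Compose it with $T_y$, branched at the three points of index $1$. This gives type $[y,1,1,2^*][3^*][a_3^*]$ in degree $m_0=Ny/4$. Mark the two entries $1$. The cost is $1$, and $d-m_0$ is prime to $N$.

Put $\kappa=N\zeta/4=\lim m_0/d$. Here \eqref{eq:budget} holds for all $i$, and $1-\rho_1\ge1-\sigma_1\ge2\zeta$. Adding the three inequalities, and using $N\ge4a_3\ge12$, we find
\[
\kappa\le\tfrac12,\qquad \rho_2,\rho_3\ge2\kappa,\qquad \rho_1\ge\tfrac13+\tfrac23\kappa,\qquad 1-\sigma_1\le\tfrac13 .
\]
So the piece is good, and all entries of $E$ are smaller than $p$. The monodromy group has order prime to $p$, as only primes dividing $Ny$ or smaller than $N$ occur. The lists $R_2$ and $R_3$ are positive, so they admit tails by Lemma \ref{lem:tail}.

The list $R_1$ consists of $-1,-1,y'$ and a multiset $A$ with entries at least $2$ and sum $S=p+2-y'<p$. Apply (F2) to $A$ and $B=[1,1,p-y']$. By (F6), the resulting function reduces to a function $\psi_0$ over $k$ with the same ramification. Place its only other critical point at $\infty$. Then $\psi_0'/\psi_0$ has the form \eqref{eq:tail}, with residues $A,-1,-1,y'-p$. These are congruent to $R_1$, so $R_1$ admits a tail, and Theorem \ref{thm:glue}(a) applies.

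\subsection{The Euclidean types}
These are $[3,3,3]$, $[2,4,4]$ and $[2,3,6]$. Put $L=a_3$. The entries $a_i$ of $E_i$ are called \emph{regular}, and the others \emph{irregular}. The irregular entries have sum $o(d)$. Give an entry $s$ of $E_i$ the \emph{curvature} $1-s/a_i$. By \eqref{eq:RH} the total curvature is $2-2g$.

The regular dessins on the torus realize $[a_1^*][a_2^*][a_3^*]$ in every degree divisible by $L$, and they are pieces of cost $1$. By Theorem \ref{thm:glue}(b), we therefore have:
\begin{equation}\label{eq:easy}
\parbox{0.82\textwidth}{\emph{a sequence of triples of Euclidean type and positive genus, with degrees prime to $L$, is eventually realizable.}}
\end{equation}
This uses no primitivity. So assume $\gcd(d,L)>1$. The partitions of $E$ are then primitive.

\begin{lemma}\label{lem:half}
Let $u$ and $d-u$ be prime to $L$. Suppose that for two of the indices $i$, some multiset $J_i$ of irregular entries of $E_i$ has sum congruent to $u$ modulo $a_i$. Then $E$ is eventually realizable.
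\end{lemma}

\begin{proof}
Let $h$ be the third index, and put $J_h=\emptyset$. We may replace all three $J_i$ by their complements among the irregular entries, and $u$ by $d-u$. So we may assume that the $J_i$ have total curvature at least $1-g\ge2-2g$.

Choose a prime $p\approx3d/4$ with $m=d-p\equiv u\pmod L$. For $i\ne h$, complete $J_i$ to a partition of $m$ by regular entries. Complete $J_h$ by regular entries and one more entry $x$. The number of these regular entries is chosen so that the triple has $m+2-2g$ entries, and $x$ is chosen so that the sum is $m$. The triple has total curvature $2-2g$, so $a_h\le x=o(d)$. In particular the number of regular entries just chosen is positive.

This triple has genus $g$, and is realizable by \eqref{eq:easy}. With $x$ marked, it is a piece of cost $g$. Apply Theorem \ref{thm:glue}(b).
\end{proof}

We apply the lemma to $E_1$ and $E_2$. For $[3,3,3]$, an entry prime to $3$ or its complement has sum $1$ modulo $3$. For $[2,4,4]$, take an odd entry of each partition. For $[2,3,6]$ with $6\mid d$, take an odd entry of $E_1$ and an entry of $E_2$ prime to $3$.

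There remains the type $[2,3,6]$ with $d\equiv2,3,4\pmod 6$. Here we need some almost-regular families on the torus. We obtain them from flat cone metrics, as in \cite{Thu,IKRSS}, and enlarge them by adding regular rows, as in \cite{KLN}.

\begin{lemma}\label{lem:flat}
Let $A_1,A_2,A_3$ be finite multisets of irregular entries for the type $[2,3,6]$. To each entry $s\in A_i$ assign the integer $6s/a_i-6$, and call these integers $b_1,\dots,b_n$. Assume that $\sum b_j=0$, that $\sum|b_j|>2$, and that some $b_j$ is not divisible by $6$.

Then $[A_1,2^*][A_2,3^*][A_3,6^*]$ is realizable in all degrees of an infinite arithmetic progression whose difference has no prime factor other than $2$ and $3$. If $A_1$ has an odd entry and $A_2$ has an entry prime to $3$, the difference can be taken to be $6$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the ring of Eisenstein integers, and let $W=\Lambda\rtimes\mu_6$ act on $\CC$. The fibers of $\CC\to\CC/W=\mP^1$ over the three branch points are
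\[
\Omega_1=\tfrac12\Lambda\setminus\Lambda,\qquad \Omega_2=\tfrac1{\sqrt{-3}}\Lambda\setminus\Lambda,\qquad \Omega_3=\Lambda .
\]
Consider a flat torus with one cone point of angle $2\pi s/a_i$ for each $s\in A_i$. If its holonomy lies in $W$, and the cone points from $A_i$ develop into $\Omega_i$, then the developing map induces a covering of the required type. Its degree is six times the area, measured in cells of $\Lambda$.

Since $\sum|b_j|>2$, there are distinct $u_j\in\CC$ with $|\mathrm{Im}\,u_j|<\pi$ and $\sum b_ju_j=2\pi\sqrt{-1}$. The multivalued form
\[
\prod_j(1+e^{u_j}z)^{b_j/6}\,\frac{dz}z
\]
defines a flat metric on $\CC^\times$ with the required cone angles. Continued along the positive real axis, it behaves like $dz/z$ at $0$ and like $\zeta\,dz/z$ at $\infty$, where $\zeta=e^{2\pi\sqrt{-1}/6}$. So both ends are cylinders of the same circumference. Truncate and glue them. We get a torus containing a cylinder, whose core has as holonomy a translation by some vector $v$. A loop crossing the core once has as holonomy a rotation of order $6$ about some point $p_0$, and we orient it so that the multiplier is $\zeta$.

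Complete these two loops to standard generators by loops around the cone points. The latter have as holonomy rotations by factors $\xi_j$ about the developed positions $p_j$ of the cone points. The single relation among the generators reads
\begin{equation}\label{eq:relation}
(1-\zeta)\,v=\sum_j\xi_1\cdots\xi_{j-1}(1-\xi_j)\,p_j .
\end{equation}
Every small change of $p_0,\dots,p_n$, with $v$ determined by \eqref{eq:relation}, is realized by a nearby metric with the same cone angles. Indeed, take a geodesic triangulation whose vertices include the cone points, and move the developed vertices equivariantly. The cylinder persists under small changes.

Scale the metric by a large factor $R$, so that changes of size $o(R)$ are allowed. Move $p_0$ into $\Lambda$, and each $p_j$ into its set $\Omega_i$. Then $(1-\xi_j)p_j\in\Lambda$. As $1-\zeta$ is a unit, $v\in\Lambda$, and the holonomy lies in $W$.

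Moving the $p_j$ further by elements of $\Lambda$, we can change $v$ by any element of size $o(R)$ of the ideal generated by the $1-\xi_j$. This ideal contains $6$. Under the last hypothesis of the lemma it contains $2$ and $3$, so it is $\Lambda$. Make the first coordinate of $v$ nonzero. By the sieve of Eratosthenes we can then adjust the second coordinate so that $v=ev_0$, where $v_0$ is a primitive lattice vector and $e$ has no prime factor other than $2$ and $3$. Under the last hypothesis we can take $e=1$.

Finally let $v_0,v_1$ be a basis of $\Lambda$. Cut along the core and insert the cylinder spanned by $v$ and a multiple of $v_1$. This increases the degree by any desired multiple of $6e$.
\end{proof}

We now finish the type $[2,3,6]$. Suppose a family from Lemma \ref{lem:flat} gives pieces of cost at most $g$, whose degrees satisfy $m\equiv3\pmod6$ if $d$ is even, and $m\equiv\pm2\pmod6$ if $d$ is odd. Then $d-m$ runs through a reduced residue class, and Theorem \ref{thm:glue}(b) applies. Marked entries are underlined below.

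If $g\ge2$, use $[\underline3,2^*][3^*][\underline3,6^*]$ for even $d$, and $[2^*][\underline4,3^*][\underline4,6^*]$ for odd $d$. So let $g=1$.

If the irregular entries of $E$ have bounded sum, we may assume that they do not vary along the sequence. By primitivity the last part of Lemma \ref{lem:flat} applies to them, and realizes $E$ itself for large $d$.

Otherwise, since the total curvature is $0$, some entry $s<a_i$ of some $E_i$ has multiplicity tending to infinity.

Let $d$ be even. If $(i,s)=(1,1)$, use $[1,2^*][3^*][\underline9,6^*]$. If $(i,s)=(3,3)$, use $[\underline3,2^*][3^*][3,6^*]$. In the other cases $i\in\{2,3\}$ and $3\nmid s$, and we apply Lemma \ref{lem:half} with $u$ odd and $u\equiv-d\pmod3$. Let $J_1$ be an odd entry. If $i=2$, let $J_2$ be one or two copies of $s$. If $i=3$, let $J_3$ be an odd entry together with zero, two or four copies of $s$.

Let $d$ be odd. If $i=2$, use $[2^*][s,3^*][\underline{12-2s},6^*]$. If $i=3$ and $s\ne3$, use $[2^*][\underline{9-s},3^*][s,s,6^*]$. There remain $(i,s)=(1,1)$ and $(3,3)$. Let $\Lambda'\subset\Lambda$ have index $j$, and divide $\CC/2\Lambda'$ by the half-turn about a point of $\Omega_i$. The quotient is a sphere covering $\CC/W$ in degree $12j$, whose only irregular entries are four copies of $s$. It is a piece of cost $0$. Add to it the piece of cost $1$
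\[
[1,1]\,[\underline2]\,[\underline2]\quad\text{if } i=1,\qquad\qquad [2,2]\,[3,\underline1]\,[3,\underline1]\quad\text{if } i=3 .
\]
These are $z^2$ and the tetrahedral covering $I_3$. As $j$ varies, $d-m$ runs through a reduced class modulo $12$, and Theorem \ref{thm:glue}(b) applies.

This exhausts the types and proves Proposition \ref{prop:triples}. \qed

\end{document}
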